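\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\met}{\mathsf{d}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\hk}{\mathsf{p}}
\newcommand{\B}{\mathsf{b}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\GE}{\mathrm{GE}}
\newcommand{\TE}{\mathrm{TE}}
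\newcommand{\CP}{\mathrm{CP}}
\newcommand{\LR}{\mathrm{LR}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\LY}{\mathrm{LY}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ric}{Ric}

\title{Gradient estimates, optimal transport, and Brownian coupling\\ on spaces with Gaussian heat kernel bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a doubling Dirichlet space with a Poincar\'e inequality, we show that three substitutes for a lower Ricci bound are equivalent:
\begin{itemize}
\item the Lipschitz estimate $\Lip(\PP_tf)\le C\Lip(f)$,
\item the pointwise gradient estimate $|\D\PP_tf|\le C\,\PP_t|\D f|$, and
\item the Li--Yau inequality.
\end{itemize}
They hold precisely when the heat flow is uniformly Lipschitz in the Wasserstein distance $W_p$ for one, and then for every, $p\in[1,\infty]$.

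As a consequence, H.-Q.~Li's gradient estimate and the Li--Yau inequality are valid on all Carnot groups, on all Lie groups of polynomial growth, and on all closed sub-Riemannian manifolds. On manifolds with a variable Ricci bound whose negative part is in the Kato class, the Feynman--Kac weight in the gradient estimate can be replaced by a constant.

The main step is the pointwise estimate
\[
c\,\frac{\met^2(x,y)}{t^2}-\frac Ct\le\partial_t\log\hk_t(x,y)\le C\,\frac{\met^2(x,y)}{t^2}+\frac Ct,
\]
which we derive from Gaussian heat kernel bounds alone. It also shows that these bounds imply a logarithmic Sobolev inequality for all heat kernel measures.
\end{abstract}

\tableofcontents

\section{Introduction}

In all that follows, $(X,\met)$ is a proper geodesic space, $\m$ is a Radon measure with full support, and $\E$ is a strongly local regular Dirichlet form on $L^2(X,\m)$. We suppose that $\E$ has a carr\'e du champ $\Gamma$ and that $\met$ is its intrinsic distance. We write $|\D f|:=\Gamma(f)^{1/2}$ and $V(x,r):=\m[B_r(x)]$. The generator is $\Delta$, the heat flows on functions and on measures are $\PP_t$ and $\HH_t$, and $\hk_t(x,y)$ is the heat kernel. Our standing assumptions are \emph{volume doubling} and the \emph{Poincar\'e inequality},
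\begin{equation}\label{PI}
V(x,2r)\le C\,V(x,r),\qquad \int_{B_r(x)}|f-f_{B_r(x)}|^2\d\m\le Cr^2\int_{B_{2r}(x)}|\D f|^2\d\m,
\end{equation}
where $f_B$ is the mean of $f$ over $B$. They are equivalent to two-sided Gaussian bounds for $\hk_t$, see Section~\ref{S:prelim}.

An estimate involving a time $t$ or a radius $r$ holds \emph{globally} if its constants do not depend on $t$ or $r$. It holds \emph{locally} if they can be chosen uniformly on every bounded range of $t$ or $r$. All results below are valid in both readings, provided hypotheses and conclusions are read in the same way.

Braun, Habermann and Sturm \cite{BHS} showed that, on an $\mathrm{RCD}(K,\infty)$ space, a variable lower Ricci bound $k$ can be expressed by a gradient estimate with any exponent $q\in[1,\infty)$, by a transport estimate with any exponent $p\in(1,\infty)$, or by a coupling of Brownian motions. As for constant $k$ in \cite{Sav}, the exponent is irrelevant because Bochner's inequality improves itself. To reach Bochner's inequality one differentiates at $t=0$ an estimate which is an equality there. This is impossible once the estimate carries a factor $C>1$. Such factors are unavoidable on sub-Riemannian spaces. They also appear as soon as $k$ is unbounded from below and one asks for deterministic bounds. Our main result is that the equivalences nevertheless survive, and that they include both endpoint exponents.

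\begin{thm}\label{T:main}
Assume \eqref{PI}. For all $p,q\in[1,\infty]$, the following are equivalent:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item the $q$-gradient estimate $\GE_q$,
\item the $p$-transport estimate $\TE_p$,
\item the coupling property $\CP$,
\item the Lipschitz regularization property $\LR$,
\item the logarithmic gradient bound $\LG$, and
\item the Li--Yau inequality $\LY$.
\end{enumerate}
In particular, the validity of \textnormal{(i)} and \textnormal{(ii)} does not depend on the exponent.
\end{thm}

The rest of the introduction defines these properties, explains where each implication is proved, and states the consequences.

\subsection{Gradient estimates with a constant}

Let $\Lip(f)$ be the Lipschitz constant of $f$ and $\lip(f)(x):=\limsup_{y\to x}|f(y)-f(x)|/\met(x,y)$ its slope.

\begin{Def}
For $q\in[1,\infty)$, the estimate $\GE_q$ holds if all Lipschitz functions $f$ with compact support satisfy
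\[
|\D\PP_tf|\le C\,\big(\PP_t|\D f|^q\big)^{1/q}\quad\m\text{-a.e.}
\]
The estimate $\GE_\infty$ holds if $\Lip(\PP_tf)\le C\Lip(f)$ for all bounded Lipschitz $f$. The property $\LR$ holds if $\Lip(\PP_tf)\le Ct^{-1/2}\|f\|_\infty$ for all bounded Borel $f$.
\end{Def}

The strongest of these is $\GE_1$. It is known as the H.-Q.~Li inequality or the quasi Bakry--\'Emery condition, whereas $\LR$ is often called the weak Bakry--\'Emery condition, see \cite{ABC}. The closest general result we know is due to Coulhon, Jiang, Koskela and Sikora \cite{CJKS}. They characterize $\LR$ by $|\D\PP_tf|^2\le C\,\PP_{ct}|\D f|^2$, with exponent $2$ and with a different time on the right. We obtain exponent $1$ and the same time on both sides. The passage from $\GE_\infty$ to $\LR$ is Proposition~\ref{P:LR}, and $\GE_1$ is reached in Theorem~\ref{T:GE1}.

\subsection{Logarithmic derivatives of the heat kernel}

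\begin{Def}
The bound $\LG$ holds if $\hk_t(\cdot,y)$ is locally Lipschitz for every $y\in X$ and
\[
\lip\big(\log\hk_t(\cdot,y)\big)(x)\le C\Big(\frac1{\sqrt t}+\frac{\met(x,y)}t\Big).
\]
The inequality $\LY$ holds if for every bounded Borel $f\ge0$ which does not vanish $\m$-a.e., the function $u_t:=\PP_tf$ is locally Lipschitz and
\[
\lip(\log u_t)^2\le C\,\partial_t\log u_t+\frac{C'}t.
\]
\end{Def}

Gaussian bounds determine $\hk_t(x,y)$ only up to a factor $\e^{C\met^2(x,y)/t}$. Dividing a Gaussian bound for a derivative of $\hk_t$ by the lower bound for $\hk_t$ therefore loses such a factor. Sharp bounds for derivatives of $\log\hk_t$ have usually come from a curvature condition, as in \cite{LY,CY,BG}, or from precise kernel asymptotics. The next theorem needs neither, and everything else in this paper rests on it.

\begin{thm}\label{T:time}
Assume \eqref{PI}. Then there are $c,C>0$ such that for all $x,y\in X$,
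\begin{equation}\label{time}
c\,\frac{\met^2(x,y)}{t^2}-\frac Ct\le\partial_t\log\hk_t(x,y)\le C\,\frac{\met^2(x,y)}{t^2}+\frac Ct.
\end{equation}
\end{thm}

The proof, in Section~\ref{S:bridge}, cuts a Brownian bridge into $n$ steps. Changing the duration of one step changes $\hk_t(x,y)$ in a way that does not depend on which step is chosen, so we may average over the steps. If $n$ is of order $\met^2(x,y)/t$, a typical step stays in the range where the Gaussian bounds lose only a constant. This gives \eqref{time} in an integrated form. Changing two steps at once shows that $\log\hk_t(x,y)$ is semiconvex in $t$, which turns the integrated estimate into a pointwise one. The implications between (iv), (v) and (vi) then follow in Proposition~\ref{P:LG} and Proposition~\ref{P:LY}.

Theorem~\ref{T:time} has the following consequence, which involves no gradient estimate.

\begin{thm}\label{T:LSI}
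Assume \eqref{PI}. Then for every bounded Lipschitz function $f$, everywhere on $X$,
\[
\PP_t(f^2\log f^2)-\PP_t(f^2)\log\PP_t(f^2)\le Ct\,\PP_t|\D f|^2.
\]
\end{thm}

Both theorems apply, for instance, to symmetric uniformly elliptic operators in divergence form on $\R^n$ with measurable coefficients.

\subsection{Transport estimates and couplings}

As in \cite{BHS}, Brownian motion has generator $\Delta/2$.

\begin{Def}
For $p\in[1,\infty]$, the estimate $\TE_p$ holds if $W_p(\HH_t\mu,\HH_t\nu)\le C\,W_p(\mu,\nu)$ for all probability measures $\mu$ and $\nu$. The property $\CP$ holds if for all $x,y\in X$ and every $t$, there are coupled Brownian motions $\B^1$ and $\B^2$ starting in $x$ and $y$ with
\[
\met(\B^1_{2t},\B^2_{2t})\le C\,\met(x,y)\quad\text{a.s.}
\]
\end{Def}

The link between $\GE_q$ and $\TE_p$ for dual exponents is Kuwada's duality \cite{Kuw}. What Theorem~\ref{T:main} adds is that a bound on the expected distance implies an almost sure one. Properties (ii) and (iii) are treated in Section~\ref{S:transport}.

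\begin{remark}
The coupling in $\CP$ depends on $t$, and we do not claim a pathwise bound as in \cite{BHS}. Already on the Heisenberg group, no co-adapted coupling keeps two Brownian motions with distinct starting points at bounded distance for all times \cite{BJ}. Our constants also depend on those in \eqref{PI}, so they are not dimension-free.
\end{remark}

\subsection{Sub-Riemannian spaces and variable Ricci bounds}

\begin{cor}\label{C:subR}
Let $X_1,\dots,X_l$ be smooth vector fields satisfying H\"ormander's condition, and put $|\D f|^2:=\sum_i(X_if)^2$. Suppose that either
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $X$ is a connected Lie group of polynomial growth, for example a Carnot group, $\m$ is a Haar measure and the $X_i$ are left-invariant, or
\item $X$ is a closed connected manifold and $\m$ has a smooth positive density.
\end{enumerate}
Then all properties in Theorem~\ref{T:main}, and the conclusion of Theorem~\ref{T:LSI}, hold globally. In particular, there is a constant $C$ such that
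\[
|\D\PP_tf|\le C\,\PP_t|\D f|\quad\text{for all }t>0\text{ and }f\in C_c^\infty(X).
\]
\end{cor}

Driver and Melcher \cite{DM} proved $\GE_q$ for $q>1$ on the Heisenberg group, and Melcher \cite{Mel} extended this to nilpotent groups. Their method does not reach $q=1$, the case that yields the logarithmic Sobolev inequality. That case was settled on the Heisenberg group by H.-Q.~Li \cite{Li}, with further proofs in \cite{BBBC}. It was then obtained on H-type groups \cite{Eld,HL} and on some other groups of step two \cite{Zha,MZ}. These works rely on detailed knowledge of the heat kernel. To our knowledge, $\GE_1$, the logarithmic Sobolev inequality for the heat kernel and the Li--Yau inequality have all remained open for general Carnot groups. Our final step towards $\GE_1$ combines $\LG$ with a weighted Cheeger inequality, as in \cite{BBBC,Eld}. The new point is that both ingredients follow from general principles.

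Next, let $X$ be a complete Riemannian manifold with $\Ric\ge k$ for a continuous function $k$, which may be unbounded from below. Suppose that $k^-$ is in the Kato class, that is,
\begin{equation}\label{Kato}
\lim_{t\downarrow0}\,\sup_{x\in X}\int_0^t\PP_sk^-(x)\d s=0.
\end{equation}
The gradient estimate of \cite{BHS} was extended to this setting by Braun and G\"uneysu \cite{BGu}. It reads
\begin{equation}\label{FK}
|\D\PP_tf|(x)\le\EE_x\Big[\e^{-\int_0^{2t}k(\B_r)/2\d r}\,|\D f|(\B_{2t})\Big].
\end{equation}
The weight is in general unbounded. H\"older's inequality removes it for every exponent $q>1$, but not for $q=1$.

\begin{cor}\label{C:Kato}
Under \eqref{Kato}, all properties in Theorem~\ref{T:main} hold locally. Thus for every $T<\infty$ there is a constant $C$ such that, for $t\le T$,
\[
|\D\PP_tf|\le C\,\PP_t|\D f|\qquad\text{and}\qquad W_\infty(\HH_t\mu,\HH_t\nu)\le C\,W_\infty(\mu,\nu).
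\]
\end{cor}

The Li--Yau inequality was known under Kato conditions, see \cite{Car}; the new assertions here are the two displayed ones. The same argument applies to any tamed space \cite{ERST} that fits our setting and satisfies $\GE_\infty$ and \eqref{PI}. Doubling and Poincar\'e inequalities for tamed spaces are studied in \cite{BRRT}.

\section{Preliminaries}\label{S:prelim}

\paragraph{Constants and scaling}
The letters $c$ and $C$ denote positive constants which may change from line to line. They depend only on the constants in the hypotheses. Replacing $\met$ by $\met/\sqrt t$ and $\E$ by $t\E$ turns time $t$ into time $1$ and preserves all our estimates. We therefore prove each statement at $t=1$. In the local reading, the spaces obtained in this way from $t\le T$ satisfy the hypotheses with common constants on every bounded range of times and radii. Hence the same proofs cover both readings.

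\paragraph{Consequences of doubling and the Poincar\'e inequality}
The following facts are standard. We refer to \cite{St1,St2,St3,HSC}, to \cite{Dav} for the time derivatives in \eqref{upper}, and to \cite{KZ} for item d.

\begin{enumerate}[label=\alph*.]
\item \textbf{Volume growth.} For $0<s\le r\le2$ and $R>0$,
\begin{equation}\label{vol}
V(x,r)\le C(r/s)^C\,V(x,s)\quad\text{and}\quad V(x,R)\le C\e^{CR/s}\,V(x,s).
\end{equation}

\item \textbf{Gaussian bounds.} The heat kernel is symmetric, jointly continuous and smooth in $t$. It satisfies the Chapman--Kolmogorov identity everywhere, and $\PP_t1=1$. There is $A\ge1$ such that for $t\le4$,
\begin{align}
\hk_t(x,y)&\ge\frac1{A\,V(x,\sqrt t)}\,\e^{-A\met^2(x,y)/t},\label{lower}\\
t^j\,|\partial_t^j\hk_t(x,y)|&\le\frac A{V(x,\sqrt t)}\,\e^{-\met^2(x,y)/(At)}\quad\text{for }j=0,1,2.\label{upper}
\end{align}
By symmetry, $V(x,\sqrt t)$ may be replaced by $V(y,\sqrt t)$. Summing over annuli and using \eqref{vol}, we get
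\begin{equation}\label{moment}
\int_X\e^{\met^2(x,y)/(2At)}\,\hk_t(x,y)\d\m(y)\le C\quad\text{for }t\le4.
\end{equation}

\item \textbf{H\"older regularization.} There is $\alpha\in(0,1]$ such that for $t\le4$ and bounded Borel $f$,
\begin{equation}\label{holder}
|\PP_tf(x)-\PP_tf(y)|\le C\big(\met(x,y)/\sqrt t\big)^\alpha\,\|f\|_\infty.
\end{equation}

\item \textbf{Lipschitz functions.} A locally Lipschitz function $f$ belongs locally to $\Dom(\E)$, and $|\D f|\le\lip(f)$ holds $\m$-a.e. Conversely, a continuous $f\in\Dom(\E)$ with $|\D f|\le1$ is $1$-Lipschitz. The slope of a locally Lipschitz function is an upper gradient, so bounds on it can be integrated along geodesics.
\end{enumerate}

\paragraph{Comparison of kernels at different times}
We fix $\lambda:=4A^2$.

\begin{lma}\label{L:compare}
Let $0<\tau\le1/\lambda$ and $w,y,z\in X$ with $\met^2(y,z)\le\tau$. Then
\[
\e^{\met^2(w,y)/(2A\tau)}\,\hk_\tau(w,y)+\tau\,|\partial_\tau\hk_\tau(w,y)|\le C\,\hk_{\lambda\tau}(w,z).
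\]
\end{lma}

\begin{proof}
By \eqref{upper}, the left-hand side is at most $2A\,V(w,\sqrt\tau)^{-1}\e^{-\met^2(w,y)/(2A\tau)}$. We have $\met^2(w,z)\le2\met^2(w,y)+2\tau$ and $2A/\lambda=1/(2A)$. Hence \eqref{lower} and \eqref{vol} bound $\hk_{\lambda\tau}(w,z)$ from below by a constant multiple of the same expression.
\end{proof}

\section{Brownian bridges and the time derivative of the heat kernel}\label{S:bridge}

This section proves Theorem~\ref{T:time}. Given $x,y\in X$, we abbreviate $d:=\met(x,y)$.

\subsection{Changing the duration of one step}

For $t>0$ and an integer $n\ge2$, put $\tau:=t/n$. The \emph{$n$-step bridge} from $x$ to $y$ in time $t$ is the random sequence $Z_0=x,Z_1,\dots,Z_{n-1},Z_n=y$ whose inner points have the law
\[
\frac1{\hk_t(x,y)}\prod_{i=1}^n\hk_\tau(z_{i-1},z_i)\d\m(z_1)\cdots\mathrm d\m(z_{n-1}),\qquad z_0:=x,\quad z_n:=y.
\]
We set $D_i:=\met^2(Z_{i-1},Z_i)/\tau$. By the Chapman--Kolmogorov identity, for all $\theta>0$ and \emph{every} $i\in\{1,\dots,n\}$,
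\begin{equation}\label{insert}
\EE\bigg[\frac{\hk_{\theta\tau}(Z_{i-1},Z_i)}{\hk_\tau(Z_{i-1},Z_i)}\bigg]=\frac{\hk_{t+(\theta-1)\tau}(x,y)}{\hk_t(x,y)}.
\end{equation}

\begin{lma}\label{L:energy}
For $t\in[1,2]$ and $n\ge2$, we have $d^2/t\le\sum_{i=1}^n\EE[D_i]\le C(n+d^2)$.
\end{lma}

\begin{proof}
The triangle and Cauchy--Schwarz inequalities give $\sum_iD_i\ge d^2/t$ pointwise.

For the upper bound, write $\EE[\exp(\sum_iD_i/(2A))]$ as an integral over $z_1,\dots,z_{n-1}$. By \eqref{upper}, the last factor satisfies
\[
\e^{\met^2(z_{n-1},y)/(2A\tau)}\,\hk_\tau(z_{n-1},y)\le A/V(y,\sqrt\tau).
\]
We then integrate out $z_{n-1},\dots,z_1$ in this order, using \eqref{moment} each time. With \eqref{lower} and \eqref{vol}, this yields
\[
\EE\Big[\exp\Big(\frac1{2A}\sum_{i=1}^nD_i\Big)\Big]\le\frac{C^{n-1}A}{V(y,\sqrt\tau)\,\hk_t(x,y)}\le C^nn^C\e^{Ad^2}.
\]
Jensen's inequality finishes the proof.
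\end{proof}

\begin{Prop}\label{P:coarse}
For $0<s\le t$ and $x,y\in X$,
\[
c\,\e^{csd^2/t^2}\le\frac{\hk_{t+s}(x,y)}{\hk_t(x,y)}\le C\,\e^{Csd^2/t^2}.
\]
\end{Prop}

\begin{proof}
Consider an $n$-step bridge in time $t\in[1,2]$, and let $\theta\tau\le4$. By \eqref{vol}, \eqref{lower} and \eqref{upper},
\[
\log\frac{\hk_{\theta\tau}(Z_{i-1},Z_i)}{\hk_\tau(Z_{i-1},Z_i)}\ge-C(1+\log^+\theta)+\Big(\frac1A-\frac A\theta\Big)D_i.
\]
Apply Jensen's inequality to \eqref{insert} and average over $i$. The result is
\begin{equation}\label{jensen}
\log\frac{\hk_{t+(\theta-1)\tau}(x,y)}{\hk_t(x,y)}\ge-C(1+\log^+\theta)+\Big(\frac1A-\frac A\theta\Big)\,\frac1n\sum_{i=1}^n\EE[D_i].
\end{equation}
By scaling, it suffices to estimate $\hk_{1+s}(x,y)/\hk_1(x,y)$ for $s\in(0,1]$.

For the lower bound, take $t:=1$, $n:=\lceil2A^2/s\rceil$ and $\theta:=1+ns$. Then $\theta\in[2A^2,2A^2+2]$, $(\theta-1)\tau=s$ and $\theta\tau\le2$. The coefficient $1/A-A/\theta$ is at least $1/(2A)$. By Lemma~\ref{L:energy}, the right-hand side of \eqref{jensen} is at least $-C+d^2/(2An)\ge-C+csd^2$.

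For the upper bound, take $n:=\lceil2+d^2\rceil$ and $\theta\in[1/2,1]$. By Lemma~\ref{L:energy}, the right-hand side of \eqref{jensen} is now at least $-C$. Thus
\[
\hk_t(x,y)\le C\,\hk_{t-h}(x,y)\quad\text{for }t\in[1,2]\text{ and }0\le h\le1/(2n).
\]
We can go from $1+s$ down to $1$ in $\lceil2ns\rceil\le7+2sd^2$ such steps, which proves the claim.
\end{proof}

\begin{cor}\label{C:upper}
For all $x,y\in X$, we have $|\partial_t\log\hk_t(x,y)|\le C(1/t+d^2/t^2)$.
\end{cor}

\begin{proof}
Let $t=1$ and $\tau:=1/(\lambda(1+d^2))$. By Lemma~\ref{L:compare} and Proposition~\ref{P:coarse},
\[
\big|\partial_t\hk_t(x,y)\big|_{t=1}\le\int_X\hk_{1-\tau}(x,w)\,|\partial_\tau\hk_\tau(w,y)|\d\m(w)\le\frac C\tau\,\hk_{1+(\lambda-1)\tau}(x,y)\le\frac C\tau\,\hk_1(x,y).\qedhere
\]
\end{proof}

The same argument controls the oscillation of $\log\hk_t$ in space.

\begin{cor}\label{C:space}
Fix $x\in X$, and put $\delta:=1+\met(x,\cdot)$. For $t\in[1/2,1]$ and every rectifiable curve $\gamma$ from $y$ to $z$,
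\begin{equation}\label{curve}
|\log\hk_t(x,y)-\log\hk_t(x,z)|\le C\Big(1+\int_\gamma\delta\Big).
\end{equation}
Moreover, for all $y,z\in X$,
\begin{equation}\label{onesided}
\hk_t(x,z)\le C\,\e^{C\delta(y)\met(y,z)}\,\hk_t(x,y).
\end{equation}
\end{cor}

\begin{proof}
Rescaling by a bounded factor, we may take $t=1$. Let $\tau:=1/(\lambda(1+d^2))$ and $\met^2(y,z)\le\tau$. Then $\tau\met^2(x,z)\le1$, so Lemma~\ref{L:compare} and Proposition~\ref{P:coarse} give
\[
\hk_1(x,y)=\int_X\hk_{1-\tau}(x,w)\,\hk_\tau(w,y)\d\m(w)\le C\,\hk_{1+(\lambda-1)\tau}(x,z)\le C\,\hk_1(x,z).
\]
Exchanging $y$ and $z$, we see that $|\log\hk_1(x,y)-\log\hk_1(x,z)|\le C$ whenever $\met(y,z)\le c/\delta(y)$.

Now cut $\gamma$ into at most $1+\varepsilon^{-1}\int_\gamma\delta$ arcs, on each of which the integral of $\delta$ is at most $\varepsilon:=\min\{c,1\}/2$. Such an arc has length at most $1/2$. If it starts in $w$, then $\delta\ge\delta(w)/2$ along it, so its length is in fact at most $c/\delta(w)$. Summing over the arcs gives \eqref{curve}.

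If $\met(y,z)\le\delta(y)$, then $\delta\le2\delta(y)$ along a geodesic from $y$ to $z$, and \eqref{onesided} follows from \eqref{curve}. Otherwise, \eqref{lower} and \eqref{upper} give $\hk_1(x,z)/\hk_1(x,y)\le A^2\e^{A\delta(y)^2}\le A^2\e^{A\delta(y)\met(y,z)}$.
\end{proof}

\subsection{Changing the duration of two steps}

The next proof uses the familiar observation that $n$ random variables with a common pairwise covariance cannot be strongly negatively correlated.

\begin{Prop}\label{P:semiconvex}
For all $x,y\in X$,
\[
\partial_t^2\log\hk_t(x,y)\ge-\frac C{t^2}\Big(1+\frac{d^2}t\Big).
\]
\end{Prop}

\begin{proof}
Let $t=1$, and consider the bridge with $n:=\lceil\lambda(1+d^2)\rceil$ steps. Put
\[
\xi_i:=(\partial_\tau\log\hk_\tau)(Z_{i-1},Z_i),\qquad a:=\frac{\partial_t\hk_t(x,y)}{\hk_t(x,y)}\bigg|_{t=1},\qquad b:=\frac{\partial_t^2\hk_t(x,y)}{\hk_t(x,y)}\bigg|_{t=1}.
\]
We differentiate the identity
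\[
\hk_{\tau_1+\dots+\tau_n}(x,y)=\int_{X^{n-1}}\prod_{i=1}^n\hk_{\tau_i}(z_{i-1},z_i)\d\m(z_1)\cdots\mathrm d\m(z_{n-1})
\]
in one variable, and in two different variables, at $\tau_1=\dots=\tau_n=\tau$. Differentiation under the integral is justified by \eqref{vol} and \eqref{upper}. We obtain
\[
\EE[\xi_i]=a\quad\text{for all }i,\qquad\EE[\xi_i\xi_j]=b\quad\text{for all }i\ne j.
\]

By Lemma~\ref{L:compare}, \eqref{insert} and Proposition~\ref{P:coarse},
\[
\EE\big[\e^{D_i/(2A)}\big]\le C\,\frac{\hk_{1+(\lambda-1)\tau}(x,y)}{\hk_1(x,y)}\le C,
\]
because $(\lambda-1)\tau\le1/(1+d^2)$. Corollary~\ref{C:upper} at time $\tau=1/n$ gives $|\xi_i|\le Cn(1+D_i)$. Hence $\EE[\xi_i^2]\le Cn^2$, and
\[
0\le\mathrm{Var}\Big(\sum_{i=1}^n\xi_i\Big)\le n(n-1)(b-a^2)+Cn^3.
\]
Since $b-a^2$ is the second derivative of $\log\hk_t(x,y)$ at $t=1$, this derivative is at least $-Cn\ge-C(1+d^2)$.
\end{proof}

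\begin{proof}[Proof of Theorem~\ref{T:time}]
The upper bound is contained in Corollary~\ref{C:upper}. For the lower bound, put $\ell(t):=\log\hk_t(x,y)$, and let $s\in(0,1/2]$. Proposition~\ref{P:coarse} at time $1-s$, and Proposition~\ref{P:semiconvex} together with Taylor's formula, give
\[
csd^2-C\le\ell(1)-\ell(1-s)\le s\,\ell'(1)+Cs^2(1+d^2),
\]
with $c$ and $C$ independent of $s$. For $s:=\min\{1/2,c/(2C)\}$, we obtain $\ell'(1)\ge cd^2/2-C'$. This is \eqref{time} at $t=1$.
\end{proof}

\section{From time derivatives to logarithmic Sobolev inequalities}\label{S:LSI}

Fix $o\in X$, and put
\[
\rho:=\hk_1(o,\cdot),\qquad\nu:=\rho\,\m,\qquad\delta:=1+\met(o,\cdot).
\]
The function $\rho$ is bounded and belongs to $\Dom(\Delta)$, and $\Delta\rho$ is the time derivative of the kernel. Theorem~\ref{T:time} therefore gives
\begin{equation}\label{lyap}
\Delta\rho\ge(c\delta^2-C)\,\rho\qquad\text{and}\qquad|\Delta\rho|\le C\delta^2\rho.
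\end{equation}
We use \eqref{lyap} in the way Lyapunov conditions are used in \cite{BBCG} and in the method of $U$-bounds of \cite{HZ}.

Inequalities for $\nu$ will first be proved for Lipschitz functions with compact support. They extend to bounded Lipschitz functions by multiplying with the cutoffs $(1-\met(\cdot,B_j(o)))^+$ and letting $j\to\infty$. Indeed, $\nu$ has Gaussian tails by \eqref{moment}.

\subsection{A weighted Poincar\'e inequality}

Since $\rho$ need not be Lipschitz, we compare it with a function that is.

\begin{lma}\label{L:phi}
There is a locally Lipschitz function $\phi$ with $c\rho\le\phi\le\rho$ and $|\D\log\phi|\le C\delta$.
\end{lma}

\begin{proof}
Let $\hat\met(y,z)$ be the infimum of $\int_\gamma\delta$ over all curves from $y$ to $z$, and let $C$ be the constant in \eqref{curve}. Define
\[
\log\phi(y):=\inf_{z\in X}\big\{\log\rho(z)+C\,\hat\met(y,z)\big\}.
\]
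By \eqref{curve}, we have $\log\rho-C\le\log\phi\le\log\rho$. The function $\log\phi$ is $C$-Lipschitz for $\hat\met$. It is thus locally Lipschitz for $\met$, with slope at most $C\delta$.
\end{proof}

\begin{Prop}\label{P:poincare}
Every bounded Lipschitz function $f$, with mean $\bar f:=\int f\d\nu$, satisfies
\[
\int_X(f-\bar f)^2\,\delta^2\d\nu\le C\int_X|\D f|^2\d\nu.
\]
\end{Prop}

\begin{proof}
Let $f$ first have compact support, and set
\[
E:=\int_X|\D f|^2\d\nu,\qquad H:=\int_Xf^2\delta^2\d\nu,\qquad I:=\int_X\frac{f^2\,|\D\rho|^2}\phi\d\m.
\]
These are finite. Testing $\Delta\rho$ against $f^2\rho/\phi\in\Dom(\E)$, and using \eqref{lyap} and Lemma~\ref{L:phi}, we find
\begin{align*}
I&=-\int_X\frac{f^2\rho}\phi\,\Delta\rho\d\m-\int_X\rho\,\Gamma\Big(\frac{f^2}\phi,\rho\Big)\d\m\\
&\le CH+\int_X\frac\rho\phi\,\big(2|f|\,|\D f|+Cf^2\delta\big)\,|\D\rho|\d\m\le CH+C\sqrt{I\,(E+H)}.
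\end{align*}
Hence $I\le C(E+H)$. Testing against $f^2$ instead gives
\[
cH-C\int_Xf^2\d\nu\le\int_Xf^2\Delta\rho\d\m=-2\int_Xf\,\Gamma(f,\rho)\d\m\le2\sqrt{IE}\le C\sqrt{E\,(E+H)}.
\]
By Young's inequality, $H\le CE+C\int f^2\d\nu$. Outside $B:=B_R(o)$ we have $f^2\le R^{-2}f^2\delta^2$. For a sufficiently large constant $R$, it follows that
\[
H\le CE+C\int_Bf^2\d\nu.
\]
This inequality extends to all bounded Lipschitz functions, and we apply it to $f-f_B$. On $B_{2R}(o)$, the density $\rho$ is comparable to the constant $1/V(o,1)$. The Poincar\'e inequality \eqref{PI} thus gives $\int(f-f_B)^2\delta^2\d\nu\le CE$. Finally, $(\bar f-f_B)^2\le\int(f-f_B)^2\d\nu\le CE$ and $\int\delta^2\d\nu\le C$, so $f_B$ may be replaced by $\bar f$.
\end{proof}

\subsection{The entropy bound}

The next lemma is a form of an inequality of Donsker and Varadhan \cite{DV}.

\begin{lma}\label{L:DV}
If $g$ is Lipschitz with compact support and $\int g^2\d\m=1$, then
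\[
\int_Xg^2\log g^2\d\m\le\E(g)+\int_Xg^2\log\frac A{V(\cdot,1)}\d\m.
\]
\end{lma}

\begin{proof}
For $\varepsilon>0$, put $v_s:=\PP_s(g^2)+\varepsilon$. Then for $s>0$,
\[
\frac{\mathrm d}{\mathrm ds}\int_Xg^2\log v_s\d\m=\int_X\Big(\frac{g^2}{v_s^2}\,\Gamma(v_s)-\frac{2g}{v_s}\,\Gamma(g,v_s)\Big)\d\m\ge-\E(g).
\]
Integrate over $s\in(0,1)$, use $v_1\le A/V(\cdot,1)+\varepsilon$ from \eqref{upper}, and let $\varepsilon\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:LSI}]
We have to show $\Ent_\nu(f^2)\le C\int|\D f|^2\d\nu$, where
\[
\Ent_\nu(h):=\int_Xh\log h\d\nu-\int_Xh\d\nu\,\log\int_Xh\d\nu=\inf_{a>0}\int_X\Big(h\log\frac ha-h+a\Big)\d\nu.
\]
Let $f$ first have compact support, normalized by $\int f^2\phi\d\m=1$, and define $E$ and $H$ as above. The last integrand is nonnegative, so we may argue as in the Holley--Stroock perturbation lemma. Choosing $a=1$, and using $\rho\le C\phi$ and $\int\phi\d\m\le1$, we get
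\[
\Ent_\nu(f^2)\le C\int_Xf^2\log f^2\,\phi\d\m.
\]
Apply Lemma~\ref{L:DV} to $g:=f\sqrt\phi$. By Lemma~\ref{L:phi}, $\E(g)\le C(E+H)$. By \eqref{lower}, $\phi\,V(\cdot,1)\ge c\,\e^{-A\delta^2}$. Therefore
\[
\int_Xf^2\log f^2\,\phi\d\m\le\E(g)+\int_Xf^2\phi\,\log\frac A{\phi\,V(\cdot,1)}\d\m\le C(E+H).
\]
The resulting inequality $\Ent_\nu(f^2)\le C(E+H)$ is homogeneous and extends to all bounded Lipschitz functions. Rothaus' lemma \cite[Lemma 5.1.4]{BGL} states that
\[
\Ent_\nu(f^2)\le\Ent_\nu\big((f-\bar f)^2\big)+2\int_X(f-\bar f)^2\d\nu.
\]
We apply the previous inequality to $f-\bar f$ and conclude by Proposition~\ref{P:poincare}.
\end{proof}

\section{Self-improvement of gradient estimates}\label{S:gradient}

We now pass from the weakest gradient estimate to the strongest, through $\LR$ and $\LG$.

\subsection{From the Lipschitz estimate to Lipschitz regularization}

\begin{Prop}\label{P:LR}
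The estimate $\GE_\infty$ implies $\LR$.
\end{Prop}

\begin{proof}
Let $h$ be bounded and Borel, and let $s\le1$. By \eqref{holder},
\[
|\PP_sh(x)-\PP_sh(y)|\le\tfrac14\|h\|_\infty+L\,\met(x,y),\quad\text{where }L:=Cs^{-1/2}\|h\|_\infty.
\]
The function $g(x):=\inf_y\{\PP_sh(y)+L\met(x,y)\}$ is therefore bounded and $L$-Lipschitz, and it satisfies $\|\PP_sh-g\|_\infty\le\|h\|_\infty/4$.

Put $t_j:=2^{-j}$. Starting from a bounded Borel function $f_0:=f$, we obtain inductively decompositions $\PP_{t_j}f_{j-1}=g_j+f_j$ with
\[
\|f_j\|_\infty\le4^{-j}\|f\|_\infty\qquad\text{and}\qquad\Lip(g_j)\le C\,2^{j/2}\,4^{-j}\|f\|_\infty.
\]
Since $t_{j-1}=2t_j$, we have $\PP_{t_{j-1}}f_{j-1}=\PP_{t_j}g_j+\PP_{t_j}f_j$. Hence $\PP_1f=\sum_{j\ge1}\PP_{t_j}g_j$, with uniform convergence. Applying $\GE_\infty$ to each term gives $\Lip(\PP_1f)\le C\|f\|_\infty$.
\end{proof}

\subsection{From Lipschitz regularization to the Li--Yau inequality}

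We first localize $\LR$. Results of this kind are known, see \cite{Dun,CJKS}. We include a short proof that works in both readings.

\begin{lma}\label{L:offdiag}
Assume $\LR$, and let $t\le1$. If a bounded Borel function $u$ vanishes on $B_R(y)$, then $\PP_tu$ is Lipschitz on $B_{R/2}(y)$ with constant at most $Ct^{-1/2}\e^{-cR^2/t}\|u\|_\infty$.
\end{lma}

\begin{proof}
For $R^2\le t$ this follows from $\LR$, so let $R^2>t$ and $\|u\|_\infty=1$. Put $t_j:=2^{-j}t$ and $R_j:=(1+2^{-j/4})R/2$. Starting from $u_0:=u$, define
\[
v_j:=\one_{B_{R_j}(y)}\,\PP_{t_j}u_{j-1}\qquad\text{and}\qquad u_j:=\PP_{t_j}u_{j-1}-v_j.
\]
Then $|u_j|\le1$, the function $u_j$ vanishes on $B_{R_j}(y)$, and $\PP_tu=\sum_{i=1}^j\PP_{t_i}v_i+\PP_{t_j}u_j$. Both $R_{j-1}-R_j$ and $R_j-R/2$ are at least $c\,2^{-j/4}R$. Hence \eqref{moment} gives
\[
\|v_j\|_\infty+\sup_{B_{R/2}(y)}|\PP_{t_j}u_j|\le C\exp\big(-c\,2^{j/2}R^2/t\big).
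\]
It follows that $\PP_tu=\sum_{j\ge1}\PP_{t_j}v_j$ on $B_{R/2}(y)$. By $\LR$, the Lipschitz constant of this sum is at most
\[
Ct^{-1/2}\sum_{j\ge1}2^{j/2}\exp\big(-c\,2^{j/2}R^2/t\big)\le Ct^{-1/2}\,\e^{-cR^2/t}.\qedhere
\]
\end{proof}

\begin{Prop}\label{P:LG}
The property $\LR$ implies $\LG$.
\end{Prop}

\begin{proof}
Let $t=1$ and $x,y\in X$. Put $L:=1+\met(x,y)$, $\tau:=1/(2L^2)$ and $u:=\hk_{1-\tau}(x,\cdot)$, so that $\hk_1(x,\cdot)=\PP_\tau u$. By \eqref{onesided} and the lower bound in Proposition~\ref{P:coarse},
\[
u(z)\le C\,\e^{CL\met(y,z)}\,\hk_{1-\tau}(x,y)\le C\,\e^{CL\met(y,z)}\,\hk_1(x,y).
\]
Write $u=\sum_{j\ge0}u_j$, where $u_j$ is the part of $u$ on $\{j\le L\met(y,\cdot)<j+1\}$. Then $\|u_j\|_\infty\le C\e^{Cj}\hk_1(x,y)$, and $u_j$ vanishes on $B_{j/L}(y)$. We apply $\LR$ to $u_0$ and Lemma~\ref{L:offdiag} to the other terms. It follows that $\hk_1(x,\cdot)$ is Lipschitz on $B_{1/(2L)}(y)$, with constant at most
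\[
CL\sum_{j\ge0}\e^{Cj-cj^2}\,\hk_1(x,y)\le CL\,\hk_1(x,y).
\]
By symmetry of the kernel, this is $\LG$.
\end{proof}

\begin{Prop}\label{P:LY}
The properties $\LG$ and $\LY$ are equivalent. They imply $\LR$, and for every bounded Borel function $f$ and every $x\in X$,
\begin{equation}\label{slope}
\lip(\PP_1f)(x)\le C\int_X\big(1+\met(x,y)\big)\,\hk_1(x,y)\,|f(y)|\d\m(y).
\end{equation}
\end{Prop}

\begin{proof}
Assume $\LG$, and let $G(x)$ be the right-hand side of \eqref{slope}. The function $G$ is continuous by \eqref{vol}, \eqref{upper} and dominated convergence. Integrating $\LG$ along a geodesic $\gamma$ from $x$ to $x'$ and using Fubini's theorem, we get $|\PP_1f(x)-\PP_1f(x')|\le\int_\gamma G$. This proves \eqref{slope}. It also proves $\LR$, because $G\le C\|f\|_\infty$ by \eqref{moment}.

Now let $f\ge0$ and $u_t:=\PP_tf$. By \eqref{slope}, the Cauchy--Schwarz inequality and the lower bound in \eqref{time}, at $t=1$ we have
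\[
\lip(u_t)^2(x)\le C\,u_t(x)\int_X\big(1+\met^2(x,y)\big)\,\hk_t(x,y)\,f(y)\d\m(y)\le u_t(x)\,\big(C\,\partial_tu_t(x)+C'u_t(x)\big).
\]
Dividing by $u_t(x)^2$ gives $\LY$.

Conversely, apply $\LY$ at time $1/2$ to $f:=\hk_{1/2}(\cdot,y)$. The upper bound in \eqref{time} then gives $\LG$ at time $1$.
\end{proof}

\subsection{The pointwise gradient estimate}

We return to the notation $\rho$, $\nu$ and $\delta$ of Section~\ref{S:LSI}. The second step of the next proof adapts Ledoux's semigroup proof of Buser's inequality \cite{Led}.

\begin{Prop}\label{P:cheeger}
Assume $\LG$. For every bounded Lipschitz function $f$ there is $a\in\R$ with
\[
\int_X|f-a|\,\delta\d\nu\le C\int_X|\D f|\d\nu.
\]
\end{Prop}

\begin{proof}
Let $g\ge0$ be Lipschitz with compact support. By $\LG$, we have $|\D\rho|\le C\delta\rho$. Testing \eqref{lyap} against $g/\delta$ gives
\[
\int_Xg\,\Big(c\delta-\frac C\delta\Big)\d\nu\le-\int_X\Gamma\Big(\frac g\delta,\rho\Big)\d\m\le C\int_X\Big(|\D g|+\frac g\delta\Big)\d\nu.
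\]
For a sufficiently large constant $R\ge1$ and $B:=B_R(o)$, it follows that
\begin{equation}\label{hardy}
\int_Xg\,\delta\d\nu\le C\int_X|\D g|\d\nu+C\int_Bg\d\nu.
\end{equation}

Suppose in addition that $g$ vanishes on a Borel set $F\subset B$ with $\m[F]\ge\m[B]/2$. We claim that
\begin{equation}\label{local}
\int_Bg\d\nu\le C\int_X|\D g|\d\nu.
\end{equation}
By Proposition~\ref{P:LY}, $\LR$ holds. Together with Lemma~\ref{L:offdiag}, it gives
\[
|\D\PP_r\one_F|\le Cr^{-1/2}\,\e^{-c_0\met^2(\cdot,B)/r}\quad\text{for }r\le1,
\]
with some constant $c_0>0$. Fix $s:=\min\{1,c_0/(2A)\}$. Since $\met^2(o,\cdot)\le2R^2+2\met^2(\cdot,B)$, the lower bound \eqref{lower} shows that $\e^{-c_0\met^2(\cdot,B)/s}\le C\,V(o,1)\,\rho$. As $g$ vanishes on $F$, we obtain
\[
\int_F\PP_sg\d\m=\int_Xg\,(\PP_s\one_F-\one_F)\d\m=-\int_0^s\E(g,\PP_r\one_F)\d r\le C\,V(o,1)\int_X|\D g|\d\nu.
\]
On the other hand, $\hk_s\ge c/\m[B]$ on $B\times B$ by \eqref{vol} and \eqref{lower}. Hence $\int_F\PP_sg\d\m\ge c\int_Bg\d\m$. Since $\rho\le A/V(o,1)$, this proves \eqref{local}.

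Both \eqref{hardy} and \eqref{local} extend to bounded Lipschitz $g$. Let $a$ be a median of $f$ on $B$ with respect to $\m$. We apply the two inequalities to $(f-a)^+$ and to $(f-a)^-$, and add the results.
\end{proof}

\begin{thm}\label{T:GE1}
Assume $\LG$. Then for every bounded Lipschitz function $f$,
\begin{equation}\label{pointwise}
\lip(\PP_tf)\le C\,\PP_t|\D f|\quad\text{everywhere on }X.
\end{equation}
\end{thm}

\begin{proof}
Let $t=1$ and $o\in X$, and take $a$ from Proposition~\ref{P:cheeger}. Since $\PP_1$ preserves constants, \eqref{slope} gives
\[
\lip(\PP_1f)(o)=\lip\big(\PP_1(f-a)\big)(o)\le C\int_X|f-a|\,\delta\d\nu\le C\,\PP_1|\D f|(o).\qedhere
\]
\end{proof}

\section{Transport estimates, couplings, and applications}\label{S:transport}

\subsection{From gradient estimates to couplings}

The next statement is the endpoint case of Kuwada's duality \cite[Theorem 2.2]{Kuw}. It has a short direct proof, which we give for completeness.

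\begin{Prop}\label{P:coupling}
The estimate \eqref{pointwise} implies $\CP$, and $\CP$ implies $\TE_p$ for every $p\in[1,\infty]$.
\end{Prop}

\begin{proof}
Let $C$ be the constant in \eqref{pointwise}. Fix $x,y\in X$, put $d:=\met(x,y)$, and let $\gamma\colon[0,d]\to X$ be a unit speed geodesic from $x$ to $y$. Let $F\subset X$ be compact. Choose a nonincreasing $\psi\in C^1(\R)$ which equals $1$ on $(-\infty,0]$ and $0$ on $[\varepsilon,\infty)$. The functions $f_s:=\psi(\met(\cdot,F)-Cs)$ satisfy $C|\D f_s|\le\partial_sf_s$. The function $\Phi(s):=\PP_tf_s(\gamma_s)$ is Lipschitz, and by \eqref{pointwise},
\[
\liminf_{h\downarrow0}\frac{\Phi(s+h)-\Phi(s)}h\ge\PP_t(\partial_sf_s)(\gamma_s)-\lip(\PP_tf_s)(\gamma_s)\ge0.
\]
Thus $\Phi(0)\le\Phi(d)$. Letting $\varepsilon\downarrow0$, we get
\[
\HH_t\delta_x[F]\le\HH_t\delta_y\big[\{\met(\cdot,F)\le Cd\}\big].
\]
By Strassen's theorem \cite{Str}, there is a coupling $\pi$ of $\HH_t\delta_x$ and $\HH_t\delta_y$ concentrated on $\{\met\le Cd\}$. As in \cite[Lemma 5.1]{BHS}, we disintegrate the laws of the two Brownian motions with respect to their positions at time $2t$ and integrate the product of the conditional laws against $\pi$. This proves $\CP$.

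Now assume $\CP$. For each $(x,y)$, the couplings of $\HH_t\delta_x$ and $\HH_t\delta_y$ concentrated on $\{\met\le C\met(x,y)\}$ form a nonempty compact set, and this set-valued map has closed graph. It therefore has a Borel selection. Integrating the selection against any coupling of $\mu$ and $\nu$ gives $\TE_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Propositions~\ref{P:LR}, \ref{P:LG} and \ref{P:LY}, and Theorem~\ref{T:GE1}, give
\[
\GE_\infty\Longrightarrow\LR\Longrightarrow\LG\Longleftrightarrow\LY\Longrightarrow\eqref{pointwise}.
\]
The estimate \eqref{pointwise} implies $\GE_q$ for every $q\in[1,\infty]$, by Jensen's inequality if $q<\infty$ and by integration along geodesics if $q=\infty$. It implies $\CP$ and every $\TE_p$ by Proposition~\ref{P:coupling}. It remains to see that each $\GE_q$ and each $\TE_p$ implies $\GE_\infty$.

If $\GE_q$ holds with $q<\infty$, then $|\D\PP_tf|\le C\Lip(f)$ for Lipschitz $f$ with compact support. Since $\PP_tf$ is continuous, $\Lip(\PP_tf)\le C\Lip(f)$. A bounded Lipschitz function is a bounded pointwise limit of compactly supported ones whose Lipschitz constants are at most $\Lip(f)+o(1)$. Hence $\GE_\infty$ follows. If $\TE_p$ holds, then
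\[
|\PP_tf(x)-\PP_tf(y)|\le\Lip(f)\,W_p(\HH_t\delta_x,\HH_t\delta_y)\le C\Lip(f)\,\met(x,y).\qedhere
\]
\end{proof}

\subsection{Verification of the hypotheses in the applications}

\begin{proof}[Proof of Corollary~\ref{C:subR}]
In both cases, the intrinsic distance is the Carnot--Carath\'eodory distance. In case (a), \eqref{PI} holds globally, and
\begin{equation}\label{gradkernel}
|\D\hk_t(\cdot,y)|(x)\le\frac C{\sqrt t\,V(x,\sqrt t)}\,\e^{-c\met^2(x,y)/t}
\end{equation}
holds for all $t>0$, see \cite{SC,VSC}. Integrating \eqref{gradkernel} in $y$ gives $\LR$ globally.

In case (b), \eqref{PI} holds globally by \cite{NSW,Jer} and compactness. The bound \eqref{gradkernel} holds for $t\le1$ by \cite{JSC}, which gives $\LR$ for these times. For $t\ge1$, we have $\Lip(\PP_tf)\le C\operatorname{osc}(\PP_{t-1}f)$. This oscillation is at most $C\e^{-ct}\|f\|_\infty$, because $\hk_1$ is bounded from below by a positive constant. So $\LR$ holds globally here as well.

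In either case, Theorems~\ref{T:main} and \ref{T:LSI} apply.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:Kato}]
By Carron, Mondello and Tewodrose \cite{CMT}, under \eqref{Kato} the manifold is bi-Lipschitz equivalent, with comparable measures, to an $\mathrm{RCD}(K,N)$ space with finite $N$. Hence \eqref{PI} holds locally. By Khasminskii's lemma, \eqref{Kato} implies
\[
\sup_{x\in X}\,\EE_x\Big[\e^{\int_0^{2T}k^-(\B_r)/2\d r}\Big]<\infty\quad\text{for every }T<\infty.
\]
Together with \eqref{FK}, this gives $\GE_\infty$ locally, and Theorem~\ref{T:main} applies.
\end{proof}

\end{document}
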